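# Quasimaps and orthogonal instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove 3d mirror symmetry between the Hilbert scheme of $n$ points on the surface of type $D_m$ and the moduli stack of $SO(2m)$-instantons of charge $n$, for all $n\ge1$ and $m\ge4$. Namely, their K-theoretic vertices satisfy exactly the same $q$-difference equations. The main ingredient is that the quantum difference equation of the Hilbert scheme is irreducible in types D and E. We deduce a crepant resolution theorem for type D vertices and an $n$-dimensional integral mirror for the quantum connection.

## 1 Introduction

### 1.1 Mirror symmetry for vertices

**1.1.1.** Let $S$ be an ADE surface. Quasimaps to $\operatorname{Hilb}^n(S)$ are counted in K-theory by a series called the *vertex* [O]. In type A, Liu [L] identified it with the vertex of Bryan–Steinberg pairs on $S\times\mathbb C$. He then drew consequences for sheaf counting from a hypothesis of 3d mirror symmetry going back to Aganagic and Okounkov [AO]: the vertices of a space and of its mirror satisfy the same scalar $q$-difference equations.

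For type $D_m$ the mirror was predicted in [IS] when $n=1$, and in [BHOO, PZ] in general. It is the moduli space of $SO(2m)$-instantons on $\mathbb C^2$, a symplectic reduction by $Sp(2n)$. This group has no nontrivial characters. So the mirror has no GIT resolution, and one cannot proceed by matching fixed points. We prove the hypothesis for this pair.

**1.1.2.** Mirror symmetry of vertices is known for hypertoric varieties [SZ], for cotangent bundles of full flag varieties [D], and for bow varieties of finite type A [BD]. The limit $q=1$ for type A instantons is treated in [KZ], a factorized limit for finite type D quivers in [DJ], and the Calabi–Yau specialization in [DKK]. For our pair, round sphere partition functions were matched in [ADF]. Here we specialize no parameter.

### 1.2 The two theories

**1.2.1.** Let $S$ have type $D_m$, and let $X=\operatorname{Hilb}^n(S)$. A one-dimensional torus $\mathsf T$ scales its symplectic form with weight $t$. The vertex $\mathsf V$ is a series in Kähler variables $z_0,\dots,z_m$. Its coefficients lie in the localized K-theory of $X$, which has dimension
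$$N=[x^n]\prod_{k\ge1}(1-x^k)^{-m-1}.$$
Throughout, we write
$$\tau=q/t,\qquad (w)_\infty=\prod_{k\ge0}(1-q^kw),\qquad (w)_d=\frac{(w)_\infty}{(q^dw)_\infty},\qquad H(w)=\frac{(tw)_\infty}{(w)_\infty}.$$

**1.2.2.** The mirror $\check X$ is the ADHM stack, i.e. the Hamiltonian reduction of
$$T^*\big(\Lambda^2\mathbb C^{2n}\oplus\operatorname{Hom}(\mathbb C^m,\mathbb C^{2n})\big)$$
by $Sp(2n)$. Its symplectic form has weight $\tau$. Its other equivariant variables are $b$, acting on $\Lambda^2$, and $a_1,\dots,a_m$, acting on $\mathbb C^m$. Put $(x_1,\dots,x_{2n})=(y_1,\dots,y_n,y_1^{-1},\dots,y_n^{-1})$ and
$$\Phi(y)=\frac{\prod_{i<j}H(bx_ix_j)\prod_{i,k}H(a_kx_i)}{\prod_\alpha H(y^\alpha)},\qquad \check{\mathsf V}(y)=\sum_{\lambda\in\mathbb Z^n}\Phi(q^\lambda y),\tag{1}$$
where $\alpha$ runs over the roots of $Sp(2n)$. The function $\check{\mathsf V}$ is the normalized vertex of $\check X$; see 5.1.1.

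**1.2.3.** The mirror map is
$$\begin{gathered}z_0=\tau^{1-n}\frac b{a_1a_2},\qquad z_1=\tau^{-n}\frac{a_1}{a_2},\qquad z_k=\frac{a_k}{a_{k+1}}\quad(2\le k\le m-2),\\ z_{m-1}=\tau^n\frac{a_{m-1}}{a_m},\qquad z_m=\tau^{n-1}a_{m-1}a_m.\end{gathered}\tag{2}$$
Let $\mathcal D$ be the ring of $q$-difference operators in $a_1,\dots,a_m,b$ with coefficients in $\mathbb C(q,t,a,b)$. It acts on $\check{\mathsf V}$ in the ordinary way. On $\mathsf V$, a shift of Kähler variables is accompanied as usual by multiplication by the corresponding line bundle (2.2.1). We linearize these bundles trivially at the fixed point of 4.1.1.

### 1.3 Main results

**1.3.1. Theorem (3d mirror symmetry).** *For all $n\ge1$ and $m\ge4$,*
$$\operatorname{Ann}_{\mathcal D}\mathsf V=\operatorname{Ann}_{\mathcal D}\check{\mathsf V}.$$
*This system of equations is irreducible of rank $N$. The same holds with $\operatorname{Hilb}^n(S)$ replaced by the Hilbert scheme of the orbifold $[\mathbb C^2/\Gamma]$ resolved by $S$.*

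**1.3.2.** Section 2 shows that $\mathsf V$ generates a difference module of rank at most $N$. Section 3 proves, in types D and E, that this module is irreducible of rank exactly $N$ (Theorem 3.2.2). So the restriction of $\mathsf V$ to any one fixed point detects all of its equations. Section 4 finds a fixed point where the restriction is the integral of $\Phi$ over the compact torus (Theorem 4.2.1). Section 5 passes from this integral to the sum $\check{\mathsf V}$, using the surface of type $D_{m+2n}$, and gives the applications.

We make no mirror statement in type E, where no ADHM description is available.

## 2 The quasimap vertex

### 2.1 Setup

**2.1.1.** Let $S\to\mathbb C^2/\Gamma$ be of type $D_m$ or $E_m$. Orient its affine Dynkin diagram, with vertices $0,\dots,m$ and imaginary root $\delta$. Let $X_\theta$ be the Nakajima variety with dimension vector $n\delta$ and framing maps $\mathsf i:\mathbb C\to V_0$, $\mathsf j:V_0\to\mathbb C$. Stability means the following:

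- nonzero subrepresentations killed by $\mathsf j$ have $\theta\cdot\dim>0$;
- proper subrepresentations containing $\operatorname{im}\mathsf i$ have $\theta\cdot\operatorname{codim}<0$.

We always take $\theta$ generic with $\theta\cdot\delta>0$ and $\theta_1,\dots,\theta_m>0$. If $\theta_0>0$, then $X_\theta=\operatorname{Hilb}^n([\mathbb C^2/\Gamma])$. If $\theta\cdot\delta$ is small, then $X_\theta=X=\operatorname{Hilb}^n(S)$. In the latter case the tautological bundle $\mathcal V_i$ has fiber $H^0(\mathcal R_i\otimes\mathcal O_Z)$ at $Z$, where $\mathcal R_i$ is the McKay bundle on $S$ [K].

The torus $\mathsf T$ scales $\mathsf j$ and the reversed arrows. Since the diagram is a tree, this action comes from scalars on $\mathbb C^2$. The tangent bundle is $T^{1/2}+t^{-1}(T^{1/2})^\vee$, where
$$T^{1/2}=\mathcal V_0+\sum_{i\to j}\operatorname{Hom}(\mathcal V_i,\mathcal V_j)-\sum_i\operatorname{End}\mathcal V_i.$$
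The space $\mathsf K=K_{\mathsf T}(X_\theta)\otimes\mathbb C(q,t)$ has dimension $N$ for every $\theta$. We adjoin $t^{1/2}$ when needed; this affects none of the statements.

**2.1.2.** Consider quasimaps from $\mathbb P^1$ of degree $d=(\deg\mathcal V_i)$ which are nonsingular at $\infty$. Their vertex is
$$\mathsf V=\mathcal K_{X_\theta}^{-1/2}\sum_d z^d\,(-\tau^{-1/2})^{\deg T^{1/2}}\operatorname{ev}_{\infty*}\big(\mathcal O^{\rm vir}\otimes\mathcal K_{\rm vir}^{1/2}\big)=1+\cdots.$$
A nonconstant quasimap has $\theta'\cdot d>0$ for every $\theta'$ in the chamber of $\theta$ [CKM]. We regard series supported in this cone as elements of the fraction field of the ring of such series.

In the localization formula, a line in $T^{1/2}$ of degree $d$ and weight $x$ at $\infty$ contributes
$$\langle x\rangle_d=\frac{(tx)_d}{(qx)_d}.\qquad\text{This satisfies}\quad\langle 1/tx\rangle_{-d}=\tau^d\langle x\rangle_d.\tag{3}$$

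### 2.2 Difference equations

**2.2.1.** For $\sigma\in\mathbb Z^{m+1}$, let $L^\sigma=\bigotimes(\det\mathcal V_i)^{\sigma_i}$, linearized trivially at a chosen fixed point $p$. On $\mathsf K$-valued series put
$$T^\sigma F(z)=L^\sigma F(q^\sigma z).$$
Restriction to $p$ turns $T^\sigma$ into the ordinary shift.

We allow any coordinates $u_0,\dots,u_m$ on a finite cover of the Kähler torus in which each $z_i$ is a monomial in $u,q,t$. The map (2) is an example. Let $\mathbb K=\mathbb C(q,t,u)$. Let $\mathcal D$ be generated over $\mathbb K$ by the operators $T^\sigma$ which realize the shifts $u_j\mapsto q^{\pm1}u_j$. We denote them by $T_{u_j}^{\pm1}$.

**2.2.2. Proposition.** *There is an operator-valued series $\Psi=1+O(z)$ such that the $\mathbb K$-span $\mathsf M$ of $\Psi^{-1}\mathsf K$ is stable under $\mathcal D$ and contains $\mathsf V$.*

*Proof.* The statement is unchanged by rescaling the $z_i$, so we use the normalization of [O]. Take $\Psi$ to be the capping operator. It has the following properties.

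1. The coefficients of $\Psi T^\sigma\mathsf V$ are Laurent polynomials in $q$ [O, §7.4].
2. The coefficients of $\Psi$ have finite limits as $q\to0$ and as $q\to\infty$. In one of these limits, $\Psi\to1$ [O, §7.1].
3. The span of $\Psi^{-1}\mathsf K$ over rational functions of $z$ is stable under every $T^\sigma$. This is the quantum difference equation, together with the rationality of its operators [OS]; see also [Zhu].

It remains to show that $\mathsf V\in\mathsf M$. We use Okounkov's rigidity argument.

On a component of the $\mathbb C^\times_q$-fixed locus, let $\mathcal V_i$ split with degrees $\lambda_{i,a}$. The contribution of this component to $T^\sigma\mathsf V$ is $q^{\sigma\cdot d\pm\frac12\deg T^{1/2}}$ times a class which is $O(q^{\Delta/2})$ at $0$ and $O(q^{-\Delta/2})$ at $\infty$. Here $\Delta$ is the signed sum of $|\deg|$ over the lines in $T^{1/2}$.

Let $v_r\in\mathbb Z^{m+1}$ count the degrees greater than $r$ at each vertex. The Cartan form is semidefinite with radical $\mathbb Z\delta$, so
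$$\Delta=\sum_a|\lambda_{0,a}|-\sum_r(v_r,n\delta-v_r)=\sum_a|\lambda_{0,a}|+\sum_r(v_r,v_r)\ge|d_0|.$$
Equality forces $d=d_0\delta$. Since $\theta\cdot\delta>0$, we get $\Delta+d_0>0$ for nonconstant quasimaps.

Also $\deg T^{1/2}\equiv d_0 \pmod 2$, again because $\delta$ is in the radical. So we can choose $\sigma$ to make the prefactor equal to $q^{d_0/2}$, or to $q^{-d_0/2}$. In both cases $T^\sigma\mathsf V$ is bounded at $q=0$ and $q=\infty$. It tends to $L^\sigma$ at $0$ in the first case and at $\infty$ in the second. Choose the case in which $\Psi\to1$ in the same limit. Then property 1 gives $\Psi T^\sigma\mathsf V=L^\sigma$, and property 3 gives $\mathsf V\in\mathsf M$. ∎

## 3 Irreducibility

In this section $X=\operatorname{Hilb}^n(S)$, with $S$ of type D or E.

### 3.1 The quantum connection

**3.1.1.** Set the cohomological weight $\hbar$ of the symplectic form to $1$. Then $\mathsf H=H^*_{\mathsf T}(S)$ is the orthogonal sum $\mathbb C1\oplus\mathfrak h$, where $\mathfrak h$ is spanned by the exceptional curves. Nakajima's creation operators give
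$$\mathsf F=H^*_{\mathsf T}(X)=\bigoplus_{\mu\vdash n}\mathsf F_\mu,\qquad\mathsf F_\mu=\bigotimes_j\operatorname{Sym}^{m_j(\mu)}\mathsf H,$$
where $m_j(\mu)$ is the number of parts equal to $j$. For $A\in\operatorname{End}\mathsf H$, let $A^{(j)}$ act as a derivation on the $j$-th factor, and put $\rho_r(A)=\sum_jj^rA^{(j)}$. Cup product with the divisor on $X$ induced by $\omega\in\mathfrak h$ is $\rho_1(\omega\cup)$ [Le].

The quantum connection is $d+\kappa\Omega$, where $\kappa$ is a parameter and $\Omega=\sum_i(c_1(\mathcal V_i)\star)\,d\log z_i$. It was computed by Maulik and Oblomkov [MO, Theorem 2.1; §7 for types D and E]. Put $Q=z^\delta$. Up to signs of the variables and a nonzero overall factor in the quantum part,
$$\Omega=\sum_i(c_1(\mathcal V_i)\cup)\,d\log z_i+\sum_{\alpha>0,\;k\in\mathbb Z}C_{\alpha,k}\,d\log(1-Q^kz^\alpha)+\Omega_0.\tag{4}$$
Here $\alpha$ runs over the finite positive roots. The form $\Omega_0$ is a combination of the forms $d\log(1-Q^k)$ with constant operator coefficients. The operators $C_{\alpha,k}={:}e_\alpha(-k)e_{-\alpha}(k){:}$ act through the basic representation of the affine Lie algebra.

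Let $\alpha_j$ be the Heisenberg operators attached to $\alpha\in\mathfrak h$, so that $[\alpha_j,\alpha_{-j}]=2j$. The vertex operator formula for $e_{\pm\alpha}$ gives
$$\sum_kC_{\alpha,k}w^k=\pm\frac{w\,(E_\alpha(w)-1)}{(1-w)^2},\tag{5}$$
where $E_\alpha(w)$ is the degree-preserving part of
$$\exp\Big(\sum_{j>0}\frac{w^j-1}{j}\alpha_{-j}\Big)\exp\Big(\sum_{j>0}\frac{1-w^{-j}}{j}\alpha_j\Big).$$

**3.1.2. Lemma.** *The operators $C_{\alpha,k}$ and $\rho_1(\omega\cup)$ act irreducibly on $\mathsf F$.*

*Proof.* Let $\mathcal A$ be the unital algebra they generate. Setting $w=1$ in (5) shows that $\mathcal A$ contains $\sum_j\alpha_{-j}\alpha_j=2\rho_1(P_\alpha)$, where $P_\alpha$ is the orthogonal projection onto $\alpha$.

The $P_\alpha$ span the self-adjoint operators on $\mathfrak h$. Indeed, the sum of simple roots along any path in the diagram is a root. By induction on path length, a quadratic form vanishing on all roots is therefore zero. Moreover, $\omega\cup$ is self-adjoint and sends $1$ to $\omega$, and $\rho_1(\mathrm{id})=n$. So $\rho_1(A)\in\mathcal A$ for every self-adjoint $A\in\operatorname{End}\mathsf H$.

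We have $[\rho_r(A),\rho_s(B)]=\rho_{r+s}([A,B])$. Repeated commutators give $\rho_r(A)\in\mathcal A$ for skew-adjoint $A$ and even $r\ge2$, and for traceless self-adjoint $A$ and odd $r\ge1$. The Vandermonde matrix of $1^2,\dots,n^2$ is invertible. Hence $A^{(j)}\in\mathcal A$ for all $A\in\mathfrak{sl}(\mathsf H)$ and all $j$.

The $\mathsf F_\mu$ are irreducible and pairwise non-isomorphic under these operators. So a nonzero invariant subspace is a sum of some of the $\mathsf F_\mu$.

Finally, by (5), $\mathcal A$ contains the coefficient of $w^n$ in $E_\alpha(w)$. This operator first applies the degree $-n$ part of $\exp\sum\alpha_j/j$, landing in the vacuum line. It then applies the degree $n$ part of $\exp\sum\alpha_{-j}/j$. It is nonzero on every $\mathsf F_\mu$, and its image has a nonzero component in every $\mathsf F_\mu$. So the invariant subspace is $\mathsf F$. ∎

**3.1.3.** The passage from residues to generic irreducibility is familiar for Casimir connections; compare [MT].

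**Proposition.** *The connection $d+\kappa\Omega$ is irreducible over $\mathbb C(\kappa,u)$.*

*Proof.* Take an invariant subspace. For some constant splitting $\mathsf F=\mathsf F_1\oplus\mathsf F_2$, it is the graph of a rational matrix $g(\kappa,u):\mathsf F_1\to\mathsf F_2$ which is regular at $\kappa=0$. Invariance says
$$dg+\kappa(\Omega_{21}+\Omega_{22}g-g\Omega_{11}-g\Omega_{12}g)=0.$$
So $g(0,u)$ is constant. After replacing $\mathsf F_1$ by the graph of this constant, we have $g=\kappa g_1+O(\kappa^2)$ and $\Omega_{21}=-dg_1$.

An exact rational form has no residues. The divisors $Q^kz^\alpha=1$ share no components with each other or with the poles of $\Omega_0$. So all $C_{\alpha,k}$ preserve $\mathsf F_1$. The remaining residues inside the torus give $(\Omega_0)_{21}=0$. Residues along the coordinate hyperplanes then show that cup products with divisors preserve $\mathsf F_1$. Now apply Lemma 3.1.2. ∎

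### 3.2 The difference module

**3.2.1.** Put $q=e^h$ and $t=e^{\kappa h}$. Let $J$ be the small $J$-function of $X$, without its logarithmic prefactor, and with the signs of the $z_i$ as in 2.1.2.

**Lemma.** *For every fixed point $p$, the coefficients of $\mathsf V|_p$ lie in $\mathbb C(\kappa)[[h]]$, and*
$$\lim_{h\to0}\mathsf V|_p=(1-Q)^{-n\kappa}J|_p.$$

*Proof.* The map $\operatorname{ev}_\infty$ has relative virtual dimension zero. By localization and Riemann–Roch, the limit exists and is the restriction of the small $I$-function.

Restore $\hbar$ and write $\kappa=\hbar/\epsilon$. The $I$-function has the form $I_0+I_1/\epsilon+\cdots$ with $I_k\in H^{2k}_{\mathsf T}(X)[[z]]$. Non-equivariantly, $X$ deforms to an affine quiver variety which has no unstable points, and hence no nonconstant quasimaps. So $I_0=1$ and $I_1=\hbar f(z)$ for a scalar series $f$.

The moment map fiber is a complete intersection [GG], so the quasimap mirror theorem [Zho] applies. It says that the $I$-function is the big $J$-function evaluated at $I_1$. By the string equation, this is $e^{\kappa f}J$.

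To find $f$, restrict to the open set $U$ of $n$ distinct points away from the exceptional curves. This is a finite quotient of the complement of a codimension two subset in $\mathbb C^{2n}$. So $\hbar\ne0$ in $H^2_{\mathsf T}(U)$.

Over $U$, the unframed representation is a sum of $n$ distinct simples with no Ext groups between different summands. A $\mathbb C^\times_q$-fixed quasimap assigns a degree $k\ge0$ to each summand, and only the framing term of $T^{1/2}$ contributes. The $I$-function on $U$ is therefore the limit of $(\sum_k\langle1\rangle_kQ^k)^n$, which is $(1-Q)^{-n\kappa}$. Hence $f=-n\log(1-Q)$. ∎

**3.2.2. Theorem.** *The module $\mathcal D\mathsf V$ equals $\mathsf M$, and is irreducible of dimension $N$ over $\mathbb K$. For every fixed point $p$, we have $\operatorname{Ann}\mathsf V=\operatorname{Ann}(\mathsf V|_p)$.*

*Proof.* Apply the fundamental solution of the quantum connection and restrict to $p$. This gives a nonzero map of differential modules from $\mathbb C(\kappa,u)\otimes\mathsf F$ to series, sending $1$ to $J|_p$. By Proposition 3.1.3, $J|_p$ generates an irreducible differential module of rank $N$. So does $v_0=(1-Q)^{-n\kappa}J|_p$. Choose a basis $\partial^\beta v_0$ of the latter module, where $\partial_j=u_j\partial/\partial u_j$.

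The operators $\delta_j=(T_{u_j}-1)/(q-1)$ tend to $\partial_j$ as $h\to0$. Consider a nontrivial combination
$$v=\sum_\beta r_\beta\,\delta^\beta\mathsf V|_p,\qquad r_\beta\in\mathbb K.$$
Clear denominators and divide by a suitable power of $q-1$. The $r_\beta$ then have limits in $\mathbb C[\kappa,u]$, not all zero. So $v$ has a nonzero limit in the module generated by $v_0$. In particular $v\ne0$.

Thus $\mathcal D(\mathsf V|_p)$ has dimension at least $N$. It is a quotient of $\mathcal D\mathsf V\subset\mathsf M$, and $\dim\mathsf M=N$. So all three modules are isomorphic, and every nonzero element has the form $v$ above.

The limit of $v$ has $N$ independent derivatives, by irreducibility. Repeating the argument with $v$ in place of $\mathsf V|_p$ gives $\dim\mathcal Dv\ge N$. So $\mathsf M$ is irreducible. ∎

## 4 One component of the vertex

From now on $S$ has type $D_m$. The vertices $0,1$ are attached to $2$, and the vertices $m-1,m$ are attached to $m-2$. Arrows point toward larger labels.

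### 4.1 The fixed point

**4.1.1.** Group the vector spaces as
$$E_1=V_0\oplus V_1,\qquad E_k=V_k\quad(2\le k\le m-2),\qquad E_{m-1}=V_{m-1}\oplus V_m.$$
Give each $E_k$ a basis $e_1,\dots,e_{2n}$, with $e_i$ of weight $t^{2n-i}$. The even-indexed vectors span $V_0$ and $V_{m-1}$. The odd-indexed vectors span $V_1$ and $V_m$.

Let $E_k\to E_{k+1}$ be $e_i\mapsto e_i$. Let $E_{k+1}\to E_k$ be $e_i\mapsto e_{i-1}$, with $e_0=0$. Put $\mathsf i(1)=e_{2n}$ and $\mathsf j=0$. The moment map vanishes at the inner vertices because the two composites agree. It vanishes at the outer vertices because the composite reverses parity. Call this representation $p$.

It is stable for every $\theta$ allowed in 2.1.1. Indeed, $\mathsf i(1)$ generates it. A subrepresentation meets $E_k$ in $\langle e_1,\dots,e_{r_k}\rangle$, with $r_1\le r_2\le\cdots$. Its dimension vector $v$ thus satisfies $v_i\ge v_0\delta_i$ for all $i$. So $\theta\cdot v>0$ unless $v=0$.

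**4.1.2.** A torus-fixed quasimap with value $p$ is a flag of graded subrepresentations compatible with the framing [L, §3.3]. All weight spaces of $p$ are lines. So these quasimaps are reduced isolated points, specified by the degrees $\lambda^k_i$ of the lines $e_i\in E_k$.

Degrees must weakly increase along nonzero arrows, and $\lambda^1_{2n}\ge0$. Equivalently,
$$\lambda^1\prec\lambda^2\prec\cdots\prec\lambda^{m-1}$$
are partitions with at most $2n$ parts. Here $\mu\prec\lambda$ means $\lambda_1\ge\mu_1\ge\lambda_2\ge\mu_2\ge\cdots$. Write $|\lambda|_e$ and $|\lambda|_o$ for the sums of the even-indexed and odd-indexed parts. The degree of the quasimap is
$$d=\big(|\lambda^1|_e,\;|\lambda^1|_o,\;|\lambda^2|,\dots,|\lambda^{m-2}|,\;|\lambda^{m-1}|_e,\;|\lambda^{m-1}|_o\big).$$

Abbreviate $(k\,|\,d)=\langle t^k\rangle_d$. All indices $i,j$ below lie between $1$ and $2n$. Put $B(\lambda,\mu)=\prod_{i,j}(j-i\,|\,\lambda_i-\mu_j)$, and let $B_0(\lambda)$ be the part of $B(\lambda,\lambda)$ with $j-i$ even. The quasimap contributes $z^d$ times
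$$\mathrm{wt}=\frac{\prod_{i\text{ even}}(2n-i\,|\,\lambda^1_i)\;\prod_{k=1}^{m-2}B(\lambda^{k+1},\lambda^k)}{B_0(\lambda^1)\,B_0(\lambda^{m-1})\prod_{k=2}^{m-2}B(\lambda^k,\lambda^k)}.\tag{6}$$
Each factor is finite and nonzero, so there is no fixed obstruction. None of this depends on $\theta$.

### 4.2 The integral formula

**4.2.1.** For $|q|,|t|<1$ and small $a,b$, define
$$I(a,b)=\frac{\oint\Phi(y)\,dy/y}{\oint\Phi(y)|_{a=b=0}\,dy/y},$$
where both integrals are over the torus $|y_i|=1$.

**Theorem.** *Under the mirror map (2), $\mathsf V|_p$ is the Taylor series of $I$.*

The proof expands $I$ as a sum of the kind used for Macdonald processes [BBC].

**4.2.2.** We use three known facts about the Macdonald polynomials $P_\lambda(x_1,\dots,x_{2n};q,t)$. In the next two products, "odd" and "even" mean the pairs $i<j$ with $j-i$ of that parity:
$$A(\lambda)=\prod_{r=1}^n(2n-2r\,|\,\lambda_{2r})\,\frac{\prod_{\rm odd}(j-i-1\,|\,\lambda_i-\lambda_j)}{\prod_{\rm even}(j-i\,|\,\lambda_i-\lambda_j)},\qquad C(\lambda)=\frac{\prod_{\rm odd}(j-i\,|\,\lambda_i-\lambda_j)}{\prod_{\rm even}(j-i-1\,|\,\lambda_i-\lambda_j)}.$$

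*The Pieri rule* [M, VI.6] states that $P_\mu\prod_iH(ax_i)=\sum_{\lambda\succ\mu}a^{|\lambda|-|\mu|}\varphi_{\lambda/\mu}P_\lambda$, where
$$\varphi_{\lambda/\mu}=\prod_{i\le j}\frac{(j-i\,|\,\lambda_i-\mu_j)}{(j-i\,|\,\lambda_i-\lambda_j)}\prod_{i<j}\frac{(j-i-1\,|\,\mu_i-\lambda_j)}{(j-i-1\,|\,\mu_i-\mu_j)}.\tag{7}$$

*The Littlewood identity* [M, VI.7, Example 4] states that
$$\prod_iH(ax_i)\prod_{i<j}H(bx_ix_j)=\sum_\lambda a^{|\lambda|_o-|\lambda|_e}\,b^{|\lambda|_e}A(\lambda)P_\lambda.\tag{8}$$
Macdonald gives the cases $a=0$ and $a=1$, with $b=1$. The general exponents follow from the Pieri rule, since exactly one $\mu\prec\lambda$ has all columns even. His coefficient is the product of $(1-q^{\rm arm}t^{{\rm leg}+1})/(1-q^{{\rm arm}+1}t^{\rm leg})$ over the squares with even leg length. The squares in row $i$ with leg length $j-i$ contribute $(j-i\,|\,\lambda_i-\lambda_{j+1})/(j-i\,|\,\lambda_i-\lambda_j)$, where $\lambda_{2n+1}=0$. This gives $A(\lambda)$.

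*The Rains–Vazirani integral* [RV], see also [RW, (3.2.1)], concerns the normalized average $\operatorname{Av}$ over the torus $|y_i|=1$ with density $\prod_\alpha H(y^\alpha)^{-1}$. It states that $\operatorname{Av}P_\nu(y,y^{-1})$ vanishes unless $\nu=(\mu_1,\mu_1,\dots,\mu_n,\mu_n)$. In that case it equals
$$\prod_{r=1}^n(2n-2r+1\,|\,\mu_r)\prod_{\square\in\mu}\frac{1-q^{{\rm arm}+1}t^{2\,{\rm leg}+1}}{1-q^{\rm arm}t^{2\,{\rm leg}+2}}=\prod_{r<s}\frac{(2s-2r+1\,|\,\mu_r-\mu_s)}{(2s-2r-1\,|\,\mu_r-\mu_s)}.\tag{9}$$

**4.2.3. Lemma.** $\operatorname{Av}\big(P_\lambda\prod_iH(ax_i)\big)=a^{|\lambda|_o-|\lambda|_e}C(\lambda)$.

*Proof.* Put $\mu_r=\lambda_{2r-1}$ and $\eta_r=\lambda_{2r}$. After applying the Pieri rule, only $\nu=(\mu_1,\mu_1,\dots,\mu_n,\mu_n)$ survives the average. In formula (7) for $\varphi_{\nu/\lambda}$, the factors with $j$ odd are trivial. The others combine to
$$\varphi_{\nu/\lambda}=\prod_{r\le s}\frac{(2s-2r+1\,|\,\mu_r-\eta_s)}{(2s-2r+1\,|\,\mu_r-\mu_s)}\prod_{r<s}\frac{(2s-2r-1\,|\,\eta_r-\mu_s)}{(2s-2r-1\,|\,\eta_r-\eta_s)}.$$
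Multiplying by (9) gives $C(\lambda)$. ∎

**4.2.4.** *Proof of Theorem 4.2.1.* Use (8) for $b$ and $a_1$, the Pieri rule for $a_2,\dots,a_{m-1}$, and Lemma 4.2.3 for $a_m$. This expresses $I$ as a sum over the chains of 4.1.2. The term of a chain is
$$A(\lambda^1)\prod_{k=1}^{m-2}\varphi_{\lambda^{k+1}/\lambda^k}\;C(\lambda^{m-1})\tag{10}$$
times the monomial $z^d$, where $z$ is given by (2) with the powers of $\tau$ omitted.

We compare (10) with (6). Let $B_<(\lambda)$ and $B_>(\lambda)$ be the parts of $B(\lambda,\lambda)$ with $i<j$ and $i>j$. Put $\|\lambda\|=\sum(i-1)\lambda_i$. Applying (3) to the second product in (7) gives
$$B(\lambda,\mu)=\tau^{\|\mu\|-\|\lambda\|}\,\varphi_{\lambda/\mu}\,B_<(\lambda)B_>(\mu).$$
Substitute this into (6). All factors at the inner vertices cancel, apart from the $\varphi$'s. By (3) again, what remains at the two ends is
$$\tau^{\|\lambda\|+\sum_{\rm odd}(\lambda_i-\lambda_j)}A(\lambda)\quad\text{at }\lambda=\lambda^1,\qquad\tau^{-\|\lambda\|-\sum_{\rm even}(\lambda_i-\lambda_j)}C(\lambda)\quad\text{at }\lambda=\lambda^{m-1}.$$
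Counting the coefficient of each $\lambda_i$, these exponents equal $(n-1)d_0+nd_1$ and $-nd_{m-1}-(n-1)d_m$. The powers of $\tau$ in (2) cancel them. ∎

**4.2.5. Corollary.** *For every $\theta$ as in 2.1.1, the vertex of $X_\theta$ has annihilator $\operatorname{Ann}I$. This is a maximal left ideal of $\mathcal D$ of codimension $N$.*

*Proof.* For $\operatorname{Hilb}^n(S)$, combine Theorems 3.2.2 and 4.2.1. For any other $\theta$, the module $\mathcal D\mathsf V$ has dimension at most $N$ by Proposition 2.2.2. Restriction to $p$ maps it onto $\mathcal DI$, which has dimension $N$. So restriction is injective. ∎

## 5 3d mirror symmetry

### 5.1 The mirror vertex

**5.1.1.** Consider maps $\mathbb P^1\to\check X$ which send $\infty$ to the origin, with the bundle trivialized there. The torus-fixed ones are the split $Sp(2n)$-bundles, indexed by $\lambda\in\mathbb Z^n$, with zero section. By (3) with $t$ and $\tau$ exchanged, the localization weight of $\lambda$ is $\Phi(q^\lambda y)/\Phi(y)$.

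We define the vertex of the stack to be the sum of these weights. Multiplying by the usual $q$-Gamma factor $\Phi(y)$ gives (1). This Jackson integral is the Dirichlet half-index of [DGP], up to normalization.

Let $0<|q|,|t|<1$. For $d\in\mathbb Z$ we have
$$|H(q^dw)|\le\text{const}\cdot|t|^{\max(-d,0)}\qquad\text{if }w\notin q^{\mathbb Z}.\tag{11}$$
The opposite inequality, with another constant, holds if $tw\notin q^{\mathbb Z}$. The nonzero weights of $\Lambda^2$ are the short roots, so their contributions to the estimate cancel. This leaves
$$\Phi(q^\lambda y)=O\big(|t|^{(m-2)\sum|\lambda_i|}\big).$$
Hence $\check{\mathsf V}$ converges absolutely to a meromorphic function.

It is not identically zero. Take $t=q\in(0,1)$, take $a_k,b<0$, and take $y$ generic and positive. Then $H(w)=1/(1-w)$, and all terms of the sum have the same sign.

**5.1.2.** Let $\vartheta(w)=(w)_\infty(q/w)_\infty$. Then $H(w)=H(\tau/w)\,\vartheta(tw)/\vartheta(w)$, and therefore
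$$\prod_iH(ax_i)=e_a(y)\prod_iH(\tau x_i/a),\qquad e_a(y)=\prod_i\frac{\vartheta(tax_i)}{\vartheta(ax_i)}.$$
The function $e_a$ is $q$-periodic in each $y_i$, and $e_{qa}=t^{-2n}e_a$. Let $\gamma_k$ be the involution of $\mathcal D$ given by
$$a_k\mapsto\tau/a_k,\qquad T_{a_k}\mapsto t^{-2n}T_{a_k}^{-1}.$$
For $D\in\mathcal D$, it follows that
$$\gamma_k(D)\Phi=e_{a_k}\cdot(D\Phi)\big|_{a_k\mapsto\tau/a_k}.\tag{12}$$

**Lemma.** *The ideal $\operatorname{Ann}I$ is preserved by every $\gamma_k$.*

*Proof.* Exchanging the vertices $m-1$ and $m$ gives an automorphism $\varsigma$ of $X$ which preserves $T^{1/2}$. So $\varsigma^*\mathsf V$ is $\mathsf V$ with $z_{m-1}$ and $z_m$ exchanged. By (2), this exchange is the substitution $a_m\mapsto\tau/a_m$. Let $\Sigma$ be $\varsigma^*$ composed with this substitution, so that $\Sigma\mathsf V=\mathsf V$.

The line bundle attached to $T_{a_m}$ is $t^{-n}\det\mathcal V_m\otimes(\det\mathcal V_{m-1})^{-1}$, where the factor $t^{-n}$ makes it trivial at $p$. Hence $\Sigma T_{a_m}\Sigma=t^{-2n}T_{a_m}^{-1}$. The other shifts commute with $\Sigma$.

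Thus $\gamma_m$ preserves $\operatorname{Ann}\mathsf V=\operatorname{Ann}I$. Since $I$ is symmetric in the $a_k$, so does every $\gamma_k$. ∎

### 5.2 Enlarging the surface

**5.2.1.** We use primes for the objects attached to type $D_{m+2n}$, with the same $n$. Order their variables as $c_1,\dots,c_{2n},a_1,\dots,a_m$. Then
$$\Phi'=\Phi\cdot\prod_{i,j}H(c_jx_i),\qquad I'|_{c=0}=I.$$
Let $T=\prod_jT_{c_j}$. We first lift equations for $I$ to equations for $I'$.

**Lemma.** *Let $D\in\operatorname{Ann}I$. There is an operator $D'\in\operatorname{Ann}I'$, with coefficients in $\mathbb K[c]$, of the form*
$$D'=g(c)\,P(T)\,D+(\text{terms of degree}>\deg g\text{ in }c).$$
*Here $g\ne0$ is homogeneous, and $P$ is a polynomial over $\mathbb C(q,t)$ with $P(1)\ne0$.*

*Proof.* The line bundle attached to $T$ is $L=t^{-n}\det\mathcal V_{2n}\otimes(\det\mathcal V_0)^{-2}$. Its eigenvalues on $\mathsf K'$ are powers of $t$. We claim that the eigenvalue $1$ has multiplicity $N$.

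The bundle $\det\mathcal R_{2n}$ has degree one on the $2n$-th exceptional curve of $S'$, and degree zero on the others. The torus acts nontrivially on this curve, because only the trivalent curve is fixed pointwise. So $\det\mathcal R_{2n}$ has exactly two weights on the fixed locus of $S'$. One occurs on the set $F_1$ of the $2n$ fixed points lying on the first $2n-1$ curves. The other occurs on the remainder $F_0$, which has Euler characteristic $m+1$.

The construction 4.1.1 for one point gives a point of $S'$ where the weight is $t$. The automorphism $\varsigma$ moves this point, since its last two vector spaces have different weights. On the other hand, $\varsigma$ fixes $F_1$ pointwise. So the weight on $F_0$ is $t$.

The weight of $t^nL$ at a fixed subscheme is the product of the weights of $\det\mathcal R_{2n}$ over its support, counted with multiplicity. Hence $L$ has weight $1$ exactly on the fixed subschemes supported in $F_0$. These form a locus of Euler characteristic $N$, by Göttsche's formula. This proves the claim.

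Now put $s=c_1$, $\Bbbk=\mathbb K(c_i/c_j)$ and $\mathcal O=\Bbbk[s]_{(s)}$. Effective degrees for $\operatorname{Hilb}^n(S')$ satisfy $d_i\ge\delta_id_0$, and $z^d$ has degree $d_{2n}-2d_0$ in $s$. So $\mathsf V'$ and $\Psi'$ are power series in $s$ over a field $R\supset\Bbbk$ of iterated Laurent series in the other variables.

Let $\Lambda=\mathsf M'\cap(\mathsf K'\otimes R[[s]])$. It is stable under all shifts, and the columns of $\Psi'^{-1}$ form an $\mathcal O$-basis of it. Thus $\Lambda/s\Lambda$ is a $\Bbbk$-form of $\mathsf K'\otimes R$, on which $T$ acts as $L$. Let $\chi$ be the characteristic polynomial of $L$. By the claim, $\chi(x)=(x-1)^N\chi_0(x)$ with $\chi_0(1)\ne0$.

Restriction to $p'$ and $s=0$ is a $T$-invariant map $\Lambda/s\Lambda\to R$. It therefore kills the generalized eigenspaces with eigenvalue other than $1$. Its image contains the $\Bbbk$-span of $\mathcal DI$, which has dimension $N$. So it is injective on the generalized eigenspace with eigenvalue $1$. It sends $D\mathsf V'$ to $DI=0$. We conclude that
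$$\chi_0(T)D\mathsf V'\in s\Lambda.$$

For $j\ge1$, the operator $\chi(q^{-j}T)$ maps $s^j\Lambda$ into $s^{j+1}\Lambda$, and $\chi(q^{-j})\ne0$. So for every $r$ there is a polynomial $P$ with $P(1)\ne0$ and $P(T)D\mathsf V'\in s^r\Lambda$.

Let $\Lambda_1\subset\Lambda$ be the $\mathcal O$-span of all shifts of $\mathsf V'$. By the Artin–Rees lemma, $s^r\Lambda\cap\Lambda_1\subset s\Lambda_1$ for large $r$. Hence $P(T)D-sD_1$ annihilates $\mathsf V'$, for some operator $D_1$ with coefficients in $\mathcal O$. Clearing denominators in $c$ gives $D'$. ∎

**5.2.2.** Next we turn the integral $I'$ into finite sums by pinching its contour. This is the residue calculus familiar from Askey–Wilson and Koornwinder polynomials; compare [S].

**Lemma.** *Let $D'\in\operatorname{Ann}I'$ have coefficients in $\mathbb K[c]$. Take generic $\xi,a,b,q,t$, and suppose that*
$$c_{2j-1}\in q^{\mathbb Z}/(t\xi_j),\qquad c_{2j}\in q^{\mathbb Z}\xi_j/t\qquad(1\le j\le n).\tag{13}$$
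*Then $\sum_{\lambda\in\mathbb Z^n}(D'\Phi')(q^\lambda\xi)=0$.*

*Proof.* Put $G=D'\Phi'$ and $C_j=\tau/c_j$. Let $r$ bound the absolute values of the exponents of the $T_{c_j}$ in $D'$. Define
$$\Pi_j=\{q^kC_j:k\ge-r\},\qquad\Pi=\bigcup_j\Pi_j.$$
Under (13), the set $Z_j=\Pi_{2j-1}\cap\Pi_{2j}^{-1}$ is a finite subset of $q^{\mathbb Z}\xi_j$. Every term of $G$ contains factors $(q^{1+k}y_j/C_{2j-1})_\infty$ and $(q^{1+k'}/y_jC_{2j})_\infty$ with $k,k'\le r$. For generic parameters, $G$ has no poles on $q^{\mathbb Z^n}\xi$. So it vanishes there outside $\prod_jZ_j$.

The sum is therefore finite. By analytic continuation, we may assume that $a,b,t$ are as small as we like, with $C$ fixed.

Now let $C$ vary, and put $e_C=\prod_je_{C_j}$. By Lemma 5.1.2 and (12),
$$\oint e_C(y)G(y)\,\frac{dy}y=0\tag{14}$$
for small $C$. The integrand is a combination of shifts of $\Phi'$, evaluated with parameters $C$ in place of $c$. On any fixed annulus, once $a,b,t$ are small, its only poles are at $y_i\in\Pi^{\pm1}$.

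Move $C$ along a generic path to a neighborhood of the point (13). As it moves, deform the unit circle within a fixed annulus to a cycle $\mathcal C$ which encloses $\Pi$ and excludes $\Pi^{-1}$. Equation (14) persists on $\mathcal C^n$.

Near the point (13), write $Z_j$ also for the corresponding subset of $\Pi_{2j-1}$. Decompose
$$\mathcal C=\mathcal C_0+\sum_j\sum_{\zeta\in Z_j}(\circ_\zeta-\circ_{1/\zeta}),$$
where $\circ_\zeta$ is a small positive circle around $\zeta$. Each pair of colliding poles lies on the same side of $\mathcal C_0$, so $\mathcal C_0$ is not pinched.

Expand $\mathcal C^n$. A term with two variables in the same $Z_j^{\pm1}$ is zero, because $\prod_\alpha(y^\alpha)_\infty$ vanishes whenever some $y^\alpha$ lies in $q^{\mathbb Z}$. A residue in $Z_j^{\pm1}$ has at most a simple pole along the divisor $\vartheta(C_{2j-1}C_{2j})=0$. There are no other singularities near (13).

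Multiply (14) by $\prod_j\vartheta(C_{2j-1}C_{2j})$ and pass to the point (13). Only the terms with exactly one variable in each $Z_j^{\pm1}$ survive. The integrand is Weyl invariant and $e_C$ is $q$-periodic, so the result is
$$2^nn!\cdot\lim\Big(\prod_j\vartheta(C_{2j-1}C_{2j})\operatorname*{Res}_{y=(C_1,C_3,\dots)}e_C\frac{dy}y\Big)\cdot\sum_{y\in\prod Z_j}G(y)=0.$$
In the middle factor, $\vartheta(C_{2j-1}C_{2j})$ cancels the denominator $\vartheta(C_{2j}y_j)$. What is left is a ratio of theta functions in $\xi$ and $t$, which is generically finite and nonzero. So the sum vanishes. ∎

**5.2.3.** *Proof of Theorem 1.3.1.* By Corollary 4.2.5, it suffices to prove $\operatorname{Ann}I=\operatorname{Ann}\check{\mathsf V}$. The left side is maximal, and the right side is proper by 5.1.1. So it is enough to show that each $D\in\operatorname{Ann}I$ kills $\check{\mathsf V}$.

Lift $D$ to $D'$ by Lemma 5.2.1, and fix generic $\xi,a,b,q,t$. The points satisfying (13) are Zariski dense in the space of $c$. Choose such a point $c^0$ with $g(c^0)\ne0$. Apply Lemma 5.2.2 at $c=q^kc^0$, divide by $q^{k\deg g}$, and let $k\to\infty$.

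By (11), the extra factors $H(c_jx_i)$ and their shifts are bounded uniformly in $k$ and $\lambda$. They tend to $1$ for each fixed $\lambda$. Every shift of $\Phi$ is absolutely summable. Dominated convergence therefore gives
$$g(c^0)\,P(1)\,(D\check{\mathsf V})(\xi)=0.$$
Hence $D\check{\mathsf V}=0$. ∎

### 5.3 Consequences

**5.3.1.** For generic $q,t$ with $0<|q|,|t|<1$, the vertex converges near $z=0$ and continues meromorphically by its difference equation [AO]. On the normalized vertex
$$\tilde{\mathsf V}=\exp\Big(\sum_j\frac{\log u_j\log L_j}{\log q}\Big)\mathsf V,$$
the ring $\mathcal D$ acts by ordinary shifts. Here $u=(a,b)$, and $L_j$ is the line bundle attached to $T_{u_j}$.

**Corollary (crepant resolution).** *In type D there is an invertible matrix $\mathsf R$, $q$-periodic in $a$ and $b$, such that*
$$\tilde{\mathsf V}\big(\operatorname{Hilb}^n(S)\big)=\mathsf R\,\tilde{\mathsf V}\big(\operatorname{Hilb}^n([\mathbb C^2/\Gamma])\big).$$
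*Moreover, $\check{\mathsf V}$ is a linear combination, with $q$-periodic coefficients, of the components of either normalized vertex.*

*Proof.* In both chambers $\mathcal D\mathsf V=\mathsf M$, and $\Psi$ is invertible. So the components of either normalized vertex form a fundamental system of solutions of the common equations. ∎

We do not compute $\mathsf R$. The comparison is necessarily one of meromorphic functions, since by Theorem 3.2.2 no component $\mathsf V|_p$ is rational.

**5.3.2.** The symmetries of instantons now act on curve counts. Under (2) we have $Q=b$.

**Corollary.** *The equations of $\mathsf V$ are invariant under the Weyl group of $O(2m)$, generated by the $\gamma_k$ and permutations of the $a_k$. They are also invariant under*
$$b\mapsto\tau/b,\qquad T_b\mapsto t^{-n(2n-1)}T_b^{-1}.$$

*Proof.* The first statement is Lemma 5.1.2 together with the symmetry of $I$. For the second, (12) has an analogue for $b$, with the factor $\prod_{i<j}\vartheta(tbx_ix_j)/\vartheta(bx_ix_j)$. This factor is $q$-periodic in $y$, so it comes out of the sum defining $\check{\mathsf V}$. ∎

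**5.3.3.** Finally, we take the cohomological limit. Mirrors for the surfaces themselves, the case $n=1$, were constructed in [BMS].

**Corollary.** *In type D, for $\kappa>0$ and small $a,b$, and with $\tau=1$ in (2),*
$$J|_p=\mathrm{const}\cdot(1-b)^{n\kappa}\oint\prod_\alpha|1-y^\alpha|^{\kappa}\prod_{i<j}(1-bx_ix_j)^{-\kappa}\prod_{i,k}(1-a_kx_i)^{-\kappa}\,\frac{dy}y.$$
*For generic $\kappa$, the differential module generated by this function is the entire equivariant quantum connection of $\operatorname{Hilb}^n(S)$.*

*Proof.* Put $t=q^\kappa$ in Theorem 4.2.1 and let $q\to1$, so that $H(w)\to(1-w)^{-\kappa}$. Then apply Lemma 3.2.1 and Proposition 3.1.3. ∎
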